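\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb, amscd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\cK}{\mathcal K}
\newcommand{\St}{\operatorname{St}}

\begin{document}

\title{Integral Orbifold K-theory and Crepant Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We give an integral decomposition for the orbifold K-theory of a compact
reduced complex orbifold $X$. It determines $K^*_{orb}(X)$, torsion included,
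from the ordinary K-theory of a resolution and of the strata of its discrepancy
divisor. In particular $K^*_{orb}(X)\cong K^*(Y)$ for every crepant resolution
$Y$, which is the isomorphism of groups conjectured by Adem and Ruan. After
tensoring with the profinite integers, the isomorphism can be chosen naturally
over all open subsets of $X$. No algebraicity is assumed, and the local groups
are arbitrary. We also treat twistings, including discrete torsion.
\end{abstract}

\maketitle
\tableofcontents

\section{Motivation}

According to orbifold string theory, an orbifold and a crepant resolution of it
should carry the same invariants. Among these invariants K-theory has a special
place, since it records D-brane charges, and such charges can have finite order.
In \cite{AR}, Adem and Ruan studied the orbifold K-theory of a compact quotient
orbifold $X$. Their decomposition theorem expresses it rationally through the
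twisted sectors $\widetilde\Sigma X$:
\begin{equation}\label{eq:AR}
K^*_{orb}(X)\otimes\Q\ \cong\ K^*(X\sqcup\widetilde\Sigma X)\otimes\Q .
\end{equation}
Twisted versions with complex coefficients were obtained in \cite{AR}, \cite{Dw}
and \cite{TX}, and there are refinements in which only the orders of the local
groups are inverted (see \cite{Lu}). All of these discard the torsion at the
primes which divide those orders. This cannot be avoided, because \eqref{eq:AR}
is false over $\Z$ already for a Kummer surface (Example \ref{ex:involution}).
On the other hand, the problem which motivated \cite{AR} is an integral one.

\medskip
\noindent
{\bf K-Orbifold String Theory Conjecture (Adem--Ruan):}
{\it If $Y$ is a crepant resolution of an orbifold $X$, then the additive groups
$K^*_{orb}(X)$ and $K^*(Y)$ are naturally isomorphic.}
\medskip

For complete algebraic orbifolds the two sides are known to have the same ranks.
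This follows from \eqref{eq:AR} and the theorem of Yasuda \cite{Ya} and
Lupercio--Poddar \cite{LP}, which extends work of Batyrev \cite{Ba} and
Denef--Loeser \cite{DL}. Integral results have needed restrictions on the
singularities. Seaton \cite{Sea} treated local groups in $SU(2)$. Other cases
follow from the derived McKay correspondence, since equivalences of derived
categories preserve topological K-theory (\cite{Bl}, \cite{HLP}). That
correspondence has been established in dimension three \cite{BKR}, for
symplectic resolutions \cite{BK} and in toroidal situations (see \cite{Ka}), but
to our knowledge it is open in general.

Our purpose is to replace \eqref{eq:AR}, for complex orbifolds, by a
decomposition which holds over the integers. The twisted sectors are replaced by
the strata of a resolution.

\medskip
\noindent
{\bf Integral Decomposition Theorem:}
{\it Let $X$ be a compact reduced complex orbifold. Let $\rho:Y\to|X|$ be a
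resolution of the underlying space such that
$K_Y-\rho^*K_X=\sum_{j\in J}(a_j-1)D_j$ has simple normal crossings. Put
$D_I=\bigcap_{j\in I}D_j$ and $D_\emptyset=Y$. Then
\[
[K^*_{orb}(X)]=\sum_{I\subset J}\ \prod_{j\in I}\Big(\frac1{a_j}-1\Big)\,[K^*(D_I)] .
\]
In particular, if $\rho$ is crepant then $K^i_{orb}(X)\cong K^i(Y)$ for $i=0,1$.}
\medskip

The brackets denote classes in the Grothendieck group of finitely generated
$\Z/2$--graded abelian groups \emph{under direct sum}. This group is free on the
cyclic groups $\Z$ and $\Z/p^e$ placed in either degree. So the rational
coefficients in the formula cause no loss, and it determines $K^*_{orb}(X)$ up
to isomorphism. Neither $X$ nor $Y$ needs to be algebraic or K\"ahler.

The full statement, Theorem \ref{thm:main}, allows twistings and is local over
$|X|$. One consequence is that a crepant resolution of $\C^n/G$, for any finite
$G\subset SL(n,\C)$, has $K^1=0$ and $K^0\cong R(G)$. Another concerns the word
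``natural'' in the conjecture. After tensoring with $\Zh=\prod_p\Z_p$, which
retains all the torsion, we obtain isomorphisms over all open subsets of $|X|$
which are compatible with inclusions and linear over $K^*(|X|)$
(Theorem \ref{thm:crepant}). We do not prove that such a compatible family exists
over $\Z$ itself, and our isomorphisms are not canonical. To this extent the
conjecture remains open; see Remark \ref{rem:natural}.

The right hand side of our formula has the shape of Batyrev's stringy Euler
number \cite{Ba}, and the use of weak factorization to show that such
expressions are invariant is familiar from \cite{BL}. The closest precedent is
due to Kawamata \cite[\S7]{Ka}, who used it to prove that $K$--equivalent
projective \emph{manifolds} have the same class in the rationalized Grothendieck
ring of categories. Detecting torsion by a Grothendieck group under direct sum
is an idea found in \cite{Ek}; for the integral cohomology of $K$--equivalent
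manifolds see \cite{SS} and the references there. Factorization of orbifolds was
applied to categorical invariants in \cite{BGLL}. What we add is that the stringy
expression, formed with the \emph{orbifold} K-theory of every stratum, is
unchanged by weighted blow-ups. These operations are flexible enough to remove
the local groups altogether. That this is possible is the destackification
theorem of Bergh \cite{Be} and Bergh--Rydh \cite{BR} in the algebraic case; in
section 4 we give a direct proof of the analytic version which we need.

\section{Orbifolds and Weighted Blow-ups}

All orbifolds will be complex analytic, and maps between them will be orbifold
morphisms, that is, morphisms of the associated stacks. We write $|W|$ for the
complex space underlying $W$ and $G_x$ for the local group at $x$. An orbifold is
\emph{reduced} if its local groups act effectively. A \emph{suborbifold} is
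closed, and is given in each chart $(V,G)$ by an invariant submanifold with the
action of the whole group $G$. Thus suborbifolds are often not reduced.

A \emph{normal crossings divisor} $D=\bigcup_{j\in J}D_j$ is always simple: the
$D_j$ are finitely many connected suborbifolds of codimension one, and those
through a given point are distinct coordinate hyperplanes in some chart. We put
$D_I=\bigcap_{j\in I}D_j$ and $D_\emptyset=W$.

We begin by recalling weighted blow-ups (see \cite{ATW}).

\begin{definition}
A \emph{weighted center} in $W$ is a connected suborbifold $Z$ of codimension
$c\geq1$, together with ideals
$\mathcal O_W=\mathcal I_0\supset\mathcal I_1\supset\cdots$ which are trivial off
$Z$ and have the following form. There are positive integers $w_1,\dots,w_c$,
and near each point of $Z$ there are coordinates $z_1,\dots,z_n$, such that
$Z=\{z_1=\dots=z_c=0\}$ and $\mathcal I_k$ is generated by the monomials
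$z_1^{e_1}\cdots z_c^{e_c}$ with $\sum w_ie_i\geq k$. The \emph{total weight} is
$d=\sum w_i$. The center is \emph{adapted} to a normal crossings divisor $D$ if
the coordinates can be chosen so that the $D_j$ through the point are coordinate
hyperplanes.
\end{definition}

The \emph{weighted blow-up} $f:W'\to W$ is the stack-theoretic
$\operatorname{Proj}$ of $\bigoplus_k\mathcal I_k$. Over a chart $V$ with
coordinates as above, it is the orbifold quotient by $\C^*$ of
\begin{equation}\label{eq:local}
\{(x_1,\dots,x_c,z_{c+1},\dots,z_n,s)\ |\ x\neq0,\ \
(s^{w_1}x_1,\dots,s^{w_c}x_c,z_{c+1},\dots,z_n)\in V\},
\end{equation}
where $\C^*$ acts with weight $w_i$ on $x_i$, weight $0$ on the $z_i$ and weight
$-1$ on $s$. The map $f$ is proper. It is an isomorphism over $W\setminus Z$, and
the set lying over $Z$ is the exceptional divisor $E=\{s=0\}$. When all the
weights are $1$ we get an ordinary blow-up. When $c=1$ we get the root
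construction of order $w_1$ along $Z$, which is given by $z_1=s^{w_1}$.

Suppose that the center is adapted to $D$. If $Z\subset D_j$, then $D_j$ is
locally $\{z_i=0\}$ for some $i\leq c$, and we put $u_j=w_i$. This number is the
order of the equation of $D_j$ in the filtration, so it is constant along $Z$.
Otherwise $D_j$ is transverse to $Z$, and we put $u_j=0$. Let
$u_I=\sum_{j\in I}u_j$. The divisor $E$ and the non-empty strict transforms
$D_j'$ form a normal crossings divisor $D'$. We call $(W',D')$ an \emph{adapted
blow-up} of $(W,D)$. The following description of its strata can be read off from
\eqref{eq:local}.

\begin{lemma}\label{lem:strata}
If $u_I<d$, then $D'_I=\bigcap_{j\in I}D'_j$ is the weighted blow-up of $D_I$
along the components of $Z\cap D_I$, each with total weight $d-u_I$, and
$D'_I\cap E$ is the exceptional divisor. If $u_I=d$, then $Z\cap D_I$ is a union
of components of $D_I$, the stratum $D_I'$ is the union of the other components,
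and $D'_I\cap E$ is empty.
\end{lemma}

From now on we fix a compact connected orbifold $X$ and put $S=|X|$. Choose
$m\geq1$ so that $\omega_X^{\otimes m}$ descends to a line bundle on $S$. If $W$
is an orbifold and $|W|\to S$ is a bimeromorphic morphism, then a local generator
$\eta$ of this line bundle pulls back to a meromorphic $m$--canonical form on the
charts of $W$. The divisor of this form does not depend on $\eta$.

\begin{definition}
A \emph{model} of $X$ is a compact orbifold $W$, with a bimeromorphic morphism
$|W|\to S$ and a normal crossings divisor $D$, such that the divisor of $\eta$ on
$W$ has the form $m\sum_j(a_j-1)D_j$. The rational numbers $a_j$ are the
\emph{log discrepancies}. A \emph{log resolution} is a model $(Y,D)$ in which $Y$
is a manifold. It is \emph{crepant} if all the $a_j$ equal $1$.
\end{definition}

The pair $(X,\emptyset)$ is a model, and log resolutions exist by Hironaka's
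theorem. When the local groups lie in $SL(n,\C)$, a resolution $\rho:Y\to S$ with
$K_Y=\rho^*K_S$ is the same thing as a crepant log resolution $(Y,\emptyset)$.
The density $|\eta|^{2/m}$ is smooth on the charts of $X$, so it is locally
integrable on every model. Hence \emph{all log discrepancies are positive}.

\begin{lemma}\label{lem:discrepancy}
An adapted blow-up $(W',D')$ of a model $(W,D)$ is a model. The divisor $D_j'$
has log discrepancy $a_j$, and $E$ has log discrepancy
\[
a_E=d+\sum_ju_j(a_j-1).
\]
\end{lemma}

\begin{proof}
The slices $\{x_k=1\}$ of \eqref{eq:local} give charts for $W'$. On such a slice
$dz_1\wedge\dots\wedge dz_n$ becomes $s^{d-1}$ times a volume form, and the
equation of $D_j$ becomes $s^{u_j}$ times an equation of $D_j'$. So $\eta$ has
order $m\big(d-1+\sum u_j(a_j-1)\big)$ along $E$.
\end{proof}

We shall use three standard results from bimeromorphic geometry.

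\medskip
\noindent{\bf (P) Principalization} (\cite{BM}, \cite{Wl}). Let $W$ be a compact
connected orbifold with a normal crossings divisor $D$, and let
$\mathcal I\neq0$ be a coherent ideal. There is a finite sequence of ordinary
adapted blow-ups of $(W,D)$, with centers lying over the zero set of
$\mathcal I$, after which $\mathcal I$ is invertible and its zero set is contained
in the resulting divisor. (Centers of codimension one are allowed. The theorem is
stated for manifolds, but the procedure commutes with local isomorphisms, so it
applies to orbifolds.)

\medskip
\noindent{\bf (C) Chow's lemma} (\cite[Corollary 2]{Hi}). If $Y\to S$ is a
bimeromorphic morphism of compact reduced complex spaces, there is a finite
sequence of blow-ups of $S$, along nowhere dense closed subspaces, whose
composite factors through $Y$.

\medskip
\noindent{\bf (F) Weak factorization} (\cite[Theorem 0.3.1]{AKMW}). Let $Y_1$ and
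$Y_2$ be compact complex manifolds, and let $Y_1\dashrightarrow Y_2$ be a
bimeromorphic map which identifies the complements of two normal crossings
divisors. Then the two pairs are joined by a chain of ordinary adapted blow-ups
and their inverses, with centers contained in the divisors. Each manifold in the
chain maps holomorphically to $Y_1$ or to $Y_2$.\footnote{The divisors in the
chain are simple, as they arise from canonical resolution and from toroidal
embeddings without self-intersection. Compare the formulation in
\cite[Theorem 2.1]{Bi}.}

\section{The K-theory of a Weighted Blow-up}

Let $W$ be a compact orbifold with a holomorphic map to $S$, and let
$\tau\in H^3(W,\Z)$, where cohomology is that of the classifying space. For an
open set $U\subset S$ we write $W_U$ for its inverse image, and
${}^\tau K^*_c(W_U)$ for the $\Z/2$--graded twisted orbifold K-theory with compact
supports. For $U=S$ and $\tau=0$ this is $K^*_{orb}(W)$.\footnote{Suborbifolds of
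reduced orbifolds are quotients, by the frame bundle construction. In section 7
we allow arbitrary compact orbifolds, which are quotients by \cite{Pa}. So all of
these groups are equivariant K-groups of compact Lie group actions. A reader who
is interested only in the untwisted theory may take $\tau=0$ throughout.}

We need only the formal properties of this theory (see \cite{Se} and
\cite[\S3]{FHT}). It has pull-backs for proper morphisms, extension by zero from
open subsets, and long exact sequences for closed subsets. It commutes with
directed unions of open sets, it is a module over untwisted K-theory, and it has
Thom isomorphisms for complex bundles. Thus a suborbifold $i:E\to W$ with normal
bundle $N$ has a Gysin map $i_*$, and $i^*i_*$ is multiplication by
$\lambda_{-1}(N^*)$. Pull-backs and Gysin maps are $K^*(S)$--linear and commute
with extension by zero. We fix a gerbe representing $\tau$, and use its pull-back
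on every orbifold which maps to $W$. Another choice changes the groups by an
isomorphism which is natural in $U$ and $K^*(S)$--linear.

\begin{lemma}\label{lem:fg}
If $U$ is subanalytic, then ${}^\tau K^*_c(W_U)$ is a finitely generated abelian
group.
\end{lemma}

\begin{proof}
By \cite{Ha} there is a finite triangulation of $|W|$ in which $|W_U|$, and each
of the closed analytic sets $\{x\ |\ |G_x|\geq k\}$, is a union of open
simplices. Over an open simplex the orbifold is the product of the simplex with
$[pt/G]$ for a finite group $G$. The K-theory with compact supports of this
product is a twisted representation group of $G$, up to a shift of degree. Now
apply the long exact sequences of the skeleta.
\end{proof}

\begin{definition}
For an open set $\Omega\subset S$, consider the subanalytic open subsets of $S$
which are contained in $\Omega$, ordered by inclusion. Let $\mathcal A(\Omega)$ be
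the category of covariant functors from this ordered set to $\Z/2$--graded
$K^*(S)$--modules which are finitely generated over $\Z$. Let
$\mathcal G(\Omega)$ be the Grothendieck group of $\mathcal A(\Omega)$ with respect
to \emph{direct sum}, tensored with $\Q$. We write $\cK(W)\in\mathcal A(S)$ for
the functor $U\mapsto{}^\tau K^*_c(W_U)$, and $[W,\tau]$ or simply $[W]$ for its
class in $\mathcal G(S)$.
\end{definition}

The next result is the topological form of the usual blow-up formula. The
algebraic K-theory of weighted blow-ups is studied in \cite{ACLP}.

\begin{proposition}\label{prop:blowup}
Let $f:W'\to W$ be a weighted blow-up with center $Z$, total weight $d$ and
exceptional divisor $E$. Then there are isomorphisms in $\mathcal A(S)$
\[
\cK(E)\cong\cK(Z)^{\oplus d},\qquad
\cK(W')\cong\cK(W)\oplus\cK(Z)^{\oplus(d-1)} .
\]
\end{proposition}

\begin{proof}
We omit the twisting from the notation. Let $p:E\to Z$ and $i:E\to W'$ be the
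natural maps, and let $t$ be the conormal bundle of $E$.

We have $E=\operatorname{Proj}R$, where
$R=\bigoplus_k\mathcal I_k/\mathcal I_{k+1}$ is a bundle of graded polynomial
algebras on $Z$. Let $N=\bigoplus_wN_w$ be the graded vector bundle dual to
$R_+/R_+^2$. A $C^\infty$ graded splitting of $R_+\to R_+/R_+^2$ identifies $R$
with the symmetric algebra of $N^*$. It therefore identifies $E$, as a smooth
orbifold over $Z$, with the quotient of the sphere bundle of $N$ by the circle
which acts on $N_w$ with weight $w$. The bundle $t$ corresponds to the standard
character of the circle.

The circle acts trivially on $Z$ and on the twisting, so the equivariant K-theory
of $Z_U$ is $K^*_c(Z_U)[t,t^{-1}]$. By the Thom isomorphism, the exact sequence
of the disk bundle and the sphere bundle takes the form
\[
\cdots\to K^*_c(Z_U)[t,t^{-1}]\xrightarrow{\ e\ }K^*_c(Z_U)[t,t^{-1}]\to
K^*_c(E_U)\to\cdots,
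\]
where $e=\prod_w\sum_k(-1)^k\Lambda^k(N_w^*)\,t^{-wk}$. This is a polynomial in
$t^{-1}$ over $K^0_{orb}(Z)$ with constant term $1$ and leading term
$\pm\det(N^*)\,t^{-d}$. Both of these coefficients are units. Hence
multiplication by $e$ is injective, and division with remainder gives
\begin{equation}\label{eq:proj}
K^*_c(E_U)=\bigoplus_{k=0}^{d-1}t^k\,p^*K^*_c(Z_U),
\end{equation}
with $p^*$ injective. This proves the first assertion.

For the second, define $\psi:K^*_c(W_U)\oplus K^*_c(Z_U)^{d-1}\to K^*_c(W'_U)$ and
$\psi_0:K^*_c(Z_U)^d\to K^*_c(E_U)$ by
\begin{align*}
\psi(y,z_1,\dots,z_{d-1})&=f^*y+\sum_{k=1}^{d-1}i_*(t^{k-1}p^*z_k),\\
\psi_0(z_0,z_1,\dots,z_{d-1})&=p^*z_0+\sum_{k=1}^{d-1}(1-t)\,t^{k-1}p^*z_k .
\end{align*}
By \eqref{eq:proj}, $\psi_0$ is an isomorphism. Since $i^*i_*$ is multiplication
by $1-t$, we have a commutative diagram
\[
\begin{CD}
K^*_c(W_U\setminus Z_U)@>>>K^*_c(W_U)\oplus K^*_c(Z_U)^{d-1}@>>>
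K^*_c(Z_U)\oplus K^*_c(Z_U)^{d-1}\\
@V{\cong}VV@VV{\psi}V@VV{\psi_0}V\\
K^*_c(W'_U\setminus E_U)@>>>K^*_c(W'_U)@>{i^*}>>K^*_c(E_U).
\end{CD}
\]
The top row is the exact sequence of the pair $(W_U,Z_U)$, with an identity map
added. The diagram also commutes with the boundary maps: on the added summand the
top boundary is zero, and the bottom boundary kills the image of $i^*i_*$. By the
five lemma $\psi$ is an isomorphism. It is natural in $U$ and $K^*(S)$--linear.
\end{proof}

We close the section by explaining what an identity in $\mathcal G(\Omega)$
implies.

\begin{lemma}\label{lem:cancel}
Suppose that $A,B\in\mathcal A(\Omega)$ have the same class in
$\mathcal G(\Omega)$. Then $A(U)\cong B(U)$ as graded abelian groups for each $U$,
and there is a $K^*(S)\otimes\Zh$--linear isomorphism of functors
$A\otimes\Zh\cong B\otimes\Zh$.
\end{lemma}

\begin{proof}
The hypothesis means that $A^{\oplus N}\oplus C\cong B^{\oplus N}\oplus C$ for
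some $N\geq1$ and some $C\in\mathcal A(\Omega)$. The first assertion follows from
the structure theorem for finitely generated abelian groups.

Now let $\mathcal V$ be a finite collection of our open sets, and let $k\geq1$.
The restrictions of $A/kA$, $B/kB$ and $C/kC$ to $\mathcal V$ are finite diagrams
of finite modules, so the Krull--Schmidt theorem applies to them. Hence the
finite set of isomorphisms $(A/kA)|_{\mathcal V}\to(B/kB)|_{\mathcal V}$ is not
empty. These sets form an inverse system, where the pairs $(\mathcal V,k)$ are
directed by inclusion and divisibility. Its limit is not empty, and an element of
the limit is an isomorphism of functors from
$\varprojlim A/kA=A\otimes\Zh$ to $B\otimes\Zh$.
\end{proof}

\section{Removing the Local Groups}

We now show that a reduced orbifold can be joined to any of its log resolutions
by adapted blow-ups. The weights which we use come from the eigenvalues of an
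element of a local group, as in the valuations of Ito and Reid \cite{IR}.

\begin{proposition}\label{prop:destack}
Let $(W,D)$ be a model such that the local groups of $W$ are trivial outside $D$.
Then $(W,D)$ is joined to a log resolution by a chain of adapted blow-ups and
their inverses, with centers contained in the divisors. The underlying spaces of
all the models in the chain map compatibly to $|W|$.
\end{proposition}

\begin{proof}
The group $G_x$ acts on the fibers at $x$ of the line bundles $\mathcal O(D_j)$,
and this gives a homomorphism $G_x\to T=(\C^*)^J$. In a chart at $x$, each $D_j$
through $x$ has an equation which is an eigenfunction for $G_x$. If $g$ is in the
kernel, these equations are $g$--invariant. Their differentials then remain
independent on the fixed submanifold of $g$, so this submanifold is not contained
in $D$, and $g=1$. We may therefore regard every $G_x$ as a subgroup of $T$,
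compatibly with the inclusions $G_y\subset G_x$ for $y$ near $x$. In particular
the local groups are abelian. For $1\neq g\in T$, the set
$W^g=\{x\ |\ g\in G_x\}$ is a suborbifold contained in $D$.

Let $M$ be the largest order of a local group, and let $W_M$ be the set of points
at which it is attained. In a chart at such a point $x$, this is the fixed set of
$G_x$. So $W_M$ is a compact suborbifold, and the subgroup $G_x\subset T$ is
constant on each of its finitely many components. We use induction on $M$, and
for fixed $M$ on the number of these components. If $M=1$ there is nothing to
prove. Otherwise choose $x\in W_M$ and $g\in G_x$ of order $r>1$. Let $Z$ be the
component of $W^g$ through $x$, and put $\zeta=e^{2\pi i/r}$.

\medskip
\noindent\emph{The center.} At a point $y\in Z$, choose coordinates which
diagonalize $G_y$ and include equations for the $D_j$ through $y$. Then $g$
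multiplies $z_i$ by $\zeta^{w_i}$, where $0\leq w_i<r$, and we number the
coordinates so that $w_i>0$ exactly when $i\leq c$. Let $\mathcal I_k$ be
generated by the monomials of weight at least $k$. If a function is multiplied by
$\zeta^w$ under $g$, with $0\leq w<r$, then every monomial in its expansion has
weight congruent to $w$ modulo $r$, and hence weight at least $w$. It follows that
the ideals $\mathcal I_k$ are the same for all coordinate systems which
diagonalize $g$. So they are $G_y$--invariant and agree on overlaps. They make
$Z$ a weighted center adapted to $D$. Let $(W',D')$ be the blow-up, and $E$ its
exceptional divisor.

\medskip
\noindent\emph{The new local groups.} Near $y$, the orbifold $W'$ is the quotient
of \eqref{eq:local} by $G_y\times\C^*$, where $G_y$ acts on $x_i$ as it does on
$z_i$, and acts trivially on $s$. Consider a point over $y$, and choose $i$ with
$x_i\neq0$ there. Let $\Gamma\subset G_y\times\C^*$ be its stabilizer. The kernel
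of $\Gamma\to G_y$ consists of $w_i$--th roots of unity, so
\begin{equation}\label{eq:order}
|\Gamma|\leq w_i\,|G_y|<r\,|G_y| .
\end{equation}
Moreover $\Gamma$ contains $\gamma=(g,\zeta^{-1})$, which multiplies $s$ by
$\zeta$ and fixes the other coordinates. Thus $\gamma$ is a reflection of order
$r$ in $E$.

\medskip
\noindent\emph{Dividing by the reflection.} Let $(V',\Gamma)$ be a small chart
of $W'$ at a point of $E$. As $W'$ is reduced, the elements of $\Gamma$ which fix
$E$ pointwise act faithfully on the normal line, and so they form a cyclic group.
Its unique subgroup of order $r$ is $\langle\gamma\rangle$. This subgroup is
therefore normal and is respected by embeddings of charts. Consequently the
charts $(V'/\langle\gamma\rangle,\Gamma/\langle\gamma\rangle)$, in which $s^r$
replaces the coordinate $s$, fit together with $W'\setminus E$ to form an
orbifold $W''$ with $|W''|=|W'|$. The image $D''$ of $D'$ has normal crossings.
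The map $W'\to W''$ is the root construction of order $r$ along the image of $E$.
So $(W'',D'')$ is a model, and $(W',D')$ is an adapted blow-up of it.

\medskip
We have $W''\setminus D''=W\setminus D$. The local groups over $W\setminus Z$ are
unchanged, and by \eqref{eq:order} those over a point $y\in Z$ have order less
than $|G_y|$. Each component of $W_M$ is either contained in $Z$ or disjoint from
it, and the component through $x$ is contained in $Z$. Hence $W''$ has no local
group of order greater than $M$, and its locus of order $M$ has fewer components
than that of $W$. This completes the induction.
\end{proof}

\begin{corollary}\label{cor:chain}
Suppose that $X$ is reduced, and let $(Y,D_Y)$ be a log resolution. There is a
model $(W,D)$, obtained from $(X,\emptyset)$ by ordinary adapted blow-ups, which
is joined to $(Y,D_Y)$ by a chain of adapted blow-ups and their inverses. All the
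models in this chain, including $W$, map compatibly to $Y$.
\end{corollary}

\begin{proof}
Apply (C) to $Y\to S$. Choose a nowhere dense closed analytic set
$\Sigma\subset S$ which contains the images of the centers in (C), the image of
$D_Y$, the points with non-trivial local group, and the points over which
$Y\to S$ is not an isomorphism. Starting from $(X,\emptyset)$, apply (P) to the
pull-back of the ideal of $\Sigma$, and then successively to the pull-backs of
the ideals of the centers in (C). We obtain a model $(W,D)$ with
$W\setminus D=S\setminus\Sigma$. By the universal property of blowing up, $W$ maps
to $Y$.

Proposition \ref{prop:destack} joins $(W,D)$, through models which map to $|W|$
and hence to $Y$, to a log resolution $(Y_1,D_1)$ with
$Y_1\setminus D_1=S\setminus\Sigma$. Applying (P) to $(Y,D_Y)$ and the ideal of
$\Sigma$ gives a log resolution $(Y_2,D_2)$ with
$Y_2\setminus D_2=S\setminus\Sigma$. Finally (F) joins $(Y_1,D_1)$ to $(Y_2,D_2)$
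through manifolds which map to $Y_1$ or $Y_2$, and so to $Y$. All the maps to $Y$
are compatible, because they agree over $S\setminus\Sigma$.
\end{proof}

\section{An Integral Decomposition for Orbifold K-theory}

We can now introduce the invariant on which the proof rests.

\begin{definition}
Let $(W,D)$ be a model and $\tau\in H^3(W,\Z)$. Put $b_j=1/a_j-1$ and
$b_I=\prod_{j\in I}b_j$. The \emph{stringy K-class} is
\[
\St(W,D,\tau)=\sum_{I\subset J}b_I\,[D_I,\tau]\ \in\ \mathcal G(S).
\]
\end{definition}

It is essential here that each stratum $D_I$ is taken with its full, possibly
non-reduced, orbifold structure.

\begin{proposition}\label{prop:invariance}
If $f:(W',D')\to(W,D)$ is an adapted blow-up of a model, then
$\St(W',D',f^*\tau)=\St(W,D,\tau)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:strata} and Proposition \ref{prop:blowup}, for every
$I\subset J$ we have
\[
[D'_I]=[D_I]+(d-u_I-1)\,[Z\cap D_I],\qquad
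[D'_I\cap E]=(d-u_I)\,[Z\cap D_I] .
\]
Both formulas remain correct when $u_I=d$. The first stratum has coefficient
$b_I$ in the stringy K-class of $W'$, and the second has coefficient
$b_I(1/a_E-1)$. Hence the difference of the two stringy K-classes is
\begin{equation}\label{eq:diff}
\sum_{I\subset J}b_I\Big(\frac{d-u_I}{a_E}-1\Big)[Z\cap D_I].
\end{equation}
Let $J_1=\{j\ |\ Z\subset D_j\}$, and write $I=I_0\sqcup I_1$ with
$I_1=I\cap J_1$. Then $Z\cap D_I=Z\cap D_{I_0}$ and $u_I=u_{I_1}$. Put
$P=\prod_{j\in J_1}(1+b_j)$. Since $b_j/(1+b_j)=1-a_j$, we have
\[
\sum_{I_1\subset J_1}b_{I_1}=P,\qquad
\sum_{I_1\subset J_1}b_{I_1}u_{I_1}=P\sum_{j\in J_1}u_j(1-a_j).
\]
So the terms of \eqref{eq:diff} with a given $I_0$ add up to
\[
b_{I_0}\,P\,\Big(\frac{d+\sum_ju_j(a_j-1)}{a_E}-1\Big)[Z\cap D_{I_0}],
\]
which is zero by Lemma \ref{lem:discrepancy}.
\end{proof}

\begin{definition}
Let $X$ be reduced and let $Y\to S$ be a resolution. Classes $\tau\in H^3(X,\Z)$
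and $\sigma\in H^3(Y,\Z)$ are \emph{compatible} if their pull-backs agree on every
reduced model which maps to both $X$ and $Y$ over $S$.
\end{definition}

The zero classes are compatible, as are the pull-backs of any class in
$H^3(S,\Z)$. Discrete torsion will be considered in section 7. Our main result is
the following.

\begin{theorem}\label{thm:main}
Let $X$ be a compact reduced complex orbifold, and let $(Y,D)$ be a log
resolution with log discrepancies $a_j$. If $\tau$ and $\sigma$ are compatible,
then in $\mathcal G(S)$ we have
\[
[X,\tau]=\sum_{I\subset J}\ \prod_{j\in I}\Big(\frac1{a_j}-1\Big)\,[D_I,\sigma].
\]
\end{theorem}

\begin{proof}
The left side is $\St(X,\emptyset,\tau)$ and the right side is $\St(Y,D,\sigma)$.
Let $W$ be the model given by Corollary \ref{cor:chain}. By Proposition
\ref{prop:invariance}, the left side equals the stringy K-class of $W$ twisted by
the pull-back of $\tau$. Next apply the same proposition along the chain from $W$
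to $Y$, twisting each model by the pull-back of $\sigma$. This shows that the
right side equals the stringy K-class of $W$ twisted by the pull-back of
$\sigma$. The two twistings on $W$ agree by hypothesis.
\end{proof}

Evaluating the functors at $U=S$ gives the formula stated in section 1.
Explicitly:

\begin{corollary}\label{cor:numbers}
For a finitely generated abelian group $A$, let $\nu(A)$ denote either its rank,
or the number of its cyclic summands of a fixed prime power order. Then for
$i=0,1$,
\[
\nu\big({}^\tau K^i_{orb}(X)\big)=\sum_{I\subset J}\ \prod_{j\in I}
\Big(\frac1{a_j}-1\Big)\,\nu\big({}^\sigma K^i(D_I)\big).
\]
These numbers determine ${}^\tau K^*_{orb}(X)$ up to isomorphism.
\end{corollary}

We call two compact reduced orbifolds \emph{$K$--equivalent} if they have a common
log resolution on which their log discrepancies agree.

\begin{corollary}
If $X$ and $X'$ are $K$--equivalent, then $K^i_{orb}(X)\cong K^i_{orb}(X')$ for
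$i=0,1$.
\end{corollary}

\begin{example}
Let $X=\C P(p,q)$, where $p$ and $q$ are distinct primes. We may take
$Y=S=\C P^1$, with $D$ consisting of the two orbifold points. Their log
discrepancies are $1/p$ and $1/q$. So $K^1_{orb}(X)=0$, and $K^0_{orb}(X)$ is free
of rank $2+(p-1)+(q-1)=p+q$. This agrees with the rational computation in
\cite[\S5]{AR}.
\end{example}

\begin{example}\label{ex:involution}
Let $\Z/2$ act effectively on a compact connected complex manifold $M$, with fixed
components $F_j$ of codimension $c_j$. Blowing up the $F_j$ and dividing by the
action gives a log resolution $Y$. The $D_j$ are disjoint projective bundles over
the $F_j$, and $a_j=c_j/2$. Therefore
\[
[K^*_{\Z/2}(M)]=[K^*(Y)]+\sum_j(2-c_j)\,[K^*(F_j)] .
\]

In particular, let $M$ be any two-dimensional complex torus, with the involution
$-1$. Then $Y$ is a K3 surface, so $K^0_{orb}(X)\cong\Z^{24}$ and
$K^1_{orb}(X)=0$. The space $S$ is obtained from $Y$ by contracting sixteen
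rational curves, and $K^1(S)$ is the cokernel of the restriction map
$H^2(Y,\Z)\to\Z^{16}$. This cokernel is dual to the quotient of the Kummer lattice
by the span of the sixteen curves, so it is $(\Z/2)^5$ (see
\cite[Chapter VIII]{BHPV}). Thus \eqref{eq:AR} does not hold over $\Z$.
\end{example}

\section{Crepant Resolutions}

We now turn to the conjecture of Adem and Ruan. With the local case in mind, we
only ask the resolution to be crepant over an open set.

\begin{theorem}\label{thm:crepant}
Let $X$ be a compact reduced complex orbifold, $(Y,D)$ a log resolution, and
$\tau,\sigma$ compatible twistings. Let $\Omega\subset S$ be an open set such that
$a_j=1$ whenever $D_j$ meets $Y_\Omega$.
\begin{enumerate}
\item For every subanalytic open set $U\subset S$ contained in $\Omega$, and for
$i=0,1$, there is an isomorphism of abelian groups
\[
{}^\tau K^i_c(X_U)\cong{}^\sigma K^i_c(Y_U).
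\]
In particular, if $Y$ is a crepant resolution then
$K^i_{orb}(X)\cong K^i(Y)$.
\item There is a family of graded $K^*(S)\otimes\Zh$--linear isomorphisms
\[
\Phi_U:{}^\tau K^*_c(X_U)\otimes\Zh\longrightarrow{}^\sigma K^*_c(Y_U)\otimes\Zh,
\]
indexed by all the open sets $U\subset\Omega$, which commutes with the maps
induced by inclusions of open sets.
\end{enumerate}
\end{theorem}

\begin{proof}
Restrict the identity of Theorem \ref{thm:main} to $\mathcal G(\Omega)$. If
$I\neq\emptyset$, then either $D_I$ does not meet $Y_\Omega$ or its coefficient is
zero. So $\cK(X)$ and $\cK(Y)$ have the same class in $\mathcal G(\Omega)$. Lemma
\ref{lem:cancel} gives (1), and it gives (2) for subanalytic $U$. An arbitrary
open set is the directed union of the subanalytic open sets which it contains.
Both K-theory with compact supports and tensoring with $\Zh$ commute with the
resulting direct limits, so (2) follows in general.
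\end{proof}

We obtain an integral McKay correspondence for every finite group.

\begin{corollary}
Let $G\subset SL(n,\C)$ be finite, and let $Y_0\to\C^n/G$ be a crepant resolution
by an algebraic variety. Then $K^1(Y_0)=0$ and $K^0(Y_0)\cong R(G)$. In particular
$K^0(Y_0)$ is free, with rank equal to the number of conjugacy classes of $G$. The
same holds with compact supports.
\end{corollary}

\begin{proof}
Let $X$ be the quotient orbifold of $\mathbb P(\C^n\oplus\C)$ by $G$, and put
$\Omega=\C^n/G$. By the theorems of Nagata and Hironaka, $Y_0\to\Omega$ extends to
a resolution $Y\to S$ in which $Y\setminus Y_0$ is a normal crossings divisor.
This is a log resolution with $Y_\Omega=Y_0$. Theorem \ref{thm:crepant} and the
Thom isomorphism give
\[
K^*_c(Y_0)\cong K^*_{G,c}(\C^n)\cong K^*_G(pt),
\]
which is $R(G)$ in degree $0$ and vanishes in degree $1$. By Poincar\'e duality
these are also the K-homology groups of $Y_0$. As $Y_0$ has the homotopy type of a
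finite complex, the universal coefficient theorem gives the result for
$K^*(Y_0)$.
\end{proof}

\begin{remark}\label{rem:natural}
Theorem \ref{thm:crepant} gives isomorphisms over $\Z$, and a natural family of
isomorphisms over $\Zh$. We have not been able to obtain a natural family of
isomorphisms over $\Z$. The difficulty is that cancellation can fail for diagrams
of finitely generated abelian groups.

Two natural statements do hold over $\Z$. First, by the definition of
$\mathcal G(\Omega)$ there is an isomorphism
$\cK(X)^{\oplus N}\oplus C\cong\cK(Y)^{\oplus N}\oplus C$ in $\mathcal A(\Omega)$
for some $N\geq1$ and some $C$. Second, let $\mathcal V$ be a finite collection of
subanalytic open sets contained in $\Omega$, and let $k\geq2$. Then there is a
natural $K^*(S)$--linear map $\phi:\cK(X)|_{\mathcal V}\to\cK(Y)|_{\mathcal V}$
whose kernels and cokernels are finite of order prime to $k$. Indeed, the group of
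natural linear maps is the kernel of a homomorphism between finitely generated
abelian groups, so its formation commutes with tensoring by $\Zh$. We can
therefore choose $\phi$ congruent to $\Phi$ modulo $k$. For each prime $p$
dividing $k$, the map $\phi_U\otimes\Z_p$ is then a surjection between isomorphic
finitely generated $\Z_p$--modules, and so it is bijective.
\end{remark}

\section{Discrete Torsion and Non-reduced Orbifolds}

A discrete torsion class in $H^2(\pi_1^{orb}(X),\mathbb S^1)$ determines a class
$\alpha\in H^2(X,\mathbb S^1)$, where the circle has the discrete topology. The
Bockstein of $\alpha$ is a twisting in $H^3(X,\Z)$, and we denote the resulting
group by ${}^\alpha K^*_{orb}(X)$. For a global quotient $M/G$ and a class coming
from $H^2(G,\mathbb S^1)$, this is the group ${}^\alpha K^*_G(M)$ of
\cite[\S7]{AR}. For such twistings, compatibility can be tested generically.

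\begin{proposition}\label{prop:flat}
Let $X$ be reduced and let $Y\to S$ be a resolution. Let $\Sigma\subset S$ be a
nowhere dense closed analytic set, outside of which $X$, $Y$ and $S$ coincide. If
$\alpha\in H^2(X,\mathbb S^1)$ and $\beta\in H^2(Y,\mathbb S^1)$ agree on
$S\setminus\Sigma$, then their Bocksteins are compatible.
\end{proposition}

\begin{proof}
Let $W$ be a reduced model which maps to $X$ and $Y$, and let
$\delta\in H^2(W,\mathbb S^1)$ be the difference of the two pull-backs. It
vanishes outside a nowhere dense closed analytic set $A\subset W$, so it comes
from the local cohomology group $H^2_A(W,\mathbb S^1)$. For any constant
coefficient group $\Lambda$, the local cohomology sheaves along $A$ vanish on the
charts in degrees less than two. In degree two there is one copy of $\Lambda$ for
each branch of $A$ of codimension one, with its complex orientation. Hence
$H^2_A(W,\Lambda)$ is a sum of copies of $\Lambda$, indexed by the irreducible
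components of $A$ of codimension one. It follows that $\delta$ lifts to
$H^2(W,\mathbb R)$, and so its Bockstein is zero.
\end{proof}

\begin{corollary}\label{cor:dt}
For such $\alpha$ and $\beta$, and any log resolution $(Y,D)$, Theorem
\ref{thm:main} determines ${}^\alpha K^*_{orb}(X)$ integrally. If $Y$ is crepant,
then ${}^\alpha K^i_{orb}(X)\cong{}^\beta K^i(Y)$ for $i=0,1$.
\end{corollary}

\begin{example}
Some hypothesis on $\alpha$ is necessary. Let $G=\Z/2\times\Z/2$ act on a product
$M$ of three elliptic curves by changing an even number of signs, and let $\alpha$
be the non-trivial discrete torsion class (see \cite{VW}). The decomposition in
\cite[\S7]{AR} shows that ${}^\alpha K^*_G(M)$ has Euler characteristic $-96$. A
crepant resolution has Euler characteristic $96$, and by the Atiyah--Hirzebruch
spectral sequence so does its K-theory with any twisting.
\end{example}

To handle arbitrary twistings one should therefore compare orbifolds with other
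orbifolds. In the algebraic setting we can do this, and we can also allow
orbifolds which are not reduced. We use the following theorem of Harper
\cite{Har}, in the form given in \cite[Theorem D]{BR}. Suppose that a birational
map between smooth proper Deligne--Mumford stacks over $\C$ identifies the
complements of two normal crossings divisors. Then it factors into ordinary
adapted blow-ups, root constructions along components of the divisors, and their
inverses, all of which are isomorphisms on the common open set. Each stack in the
chain maps to one of the two ends.

\begin{theorem}
Let $p:W\to X$ and $p':W\to X'$ be birational morphisms of connected smooth proper
Deligne--Mumford stacks over $\C$, whose generic stabilizers may be non-trivial.
Suppose that $K_{W/X}=K_{W/X'}$ as divisors. If $\tau\in H^3(X,\Z)$ and
$\tau'\in H^3(X',\Z)$ satisfy $p^*\tau=p'^*\tau'$, then
\[
{}^\tau K^i_{orb}(X)\cong{}^{\tau'}K^i_{orb}(X')\qquad\text{for }i=0,1.
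\]
\end{theorem}

\begin{proof}
The hypotheses are preserved by blowing up $W$. So by (P), which also holds
algebraically, we may assume that $K_{W/X}$ is supported on a normal crossings
divisor $D$. Then $(W,D)$ is a model of both $X$ and $X'$, with the same log
discrepancies.

Choose a proper Zariski closed set $\Sigma\subset S$ which contains the image of
$D$, and outside of which $p$ is an isomorphism. Apply (P), for the ideal of
$\Sigma$, to $(X,\emptyset)$ and to $(W,D)$. Harper's theorem joins the two
resulting pairs through models which map compatibly to $X$. Proposition
\ref{prop:invariance} does not require the models to be reduced, so
$[X,\tau]=\St(W,D,p^*\tau)$. Evaluating at $U=S$, we obtain
\[
[{}^\tau K^*_{orb}(X)]=\sum_Ib_I\,[{}^{p^*\tau}K^*_{orb}(D_I)]
\]
in the rationalized Grothendieck group of finitely generated graded abelian groups
under direct sum. The same argument for $X'$ gives the same right hand side, and
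the theorem follows.
\end{proof}

\end{document}
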